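\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Lef}{\mathbb L}
\newcommand{\Or}{\mathcal O}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Pe}{\mathcal P}
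\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\s}{\mathbf s}
\newcommand{\ee}{\mathbf e}
\newcommand{\E}{\mathsf E}
\newcommand{\FL}{F\!L}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Lauricella functions span mixed Tate periods]{Lauricella hypergeometric functions span the periods of mixed Tate motives over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brown and Dupont lifted the Taylor coefficients of the $N\times N$ matrix of Lauricella functions to motivic periods, and showed that the motivic Galois group acts on them by matrix multiplication. We prove that this accounts for the whole Galois theory of mixed Tate motives over any number field $k$. The coefficients at $k$-rational points span, over $\Q$, the effective motivic periods of weight $n$ (the real ones, if $k$ is real) if and only if $n<2N$. Thus the metabelian fundamental groupoids of punctured lines generate all mixed Tate motives, and every multiple polylogarithm at algebraic arguments is a linear combination of single integrals of powers of logarithms. This strengthens Goncharov's universality conjecture for number fields, recently proved by Kupers, Rudenko and Sierra, and gives an independent proof of it. The main tool is a local-global principle for identities among periods, which we obtain from the circle method.
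\end{abstract}

\maketitle

\section{Introduction}

Fix a number field $k\subset\C$ and a set $\Sigma=\{\sigma_0=0,\sigma_1,\ldots,\sigma_N\}$ of $N+1$ elements of $k$. The Lauricella functions attached to $\Sigma$ are the entries of the $N\times N$ matrix
\begin{equation}\label{eq:L}
(L_\Sigma)_{ij}=-s_j\int_0^{\sigma_i}x^{s_0}\prod_{l=1}^N(1-x\sigma_l^{-1})^{s_l}\,\frac{dx}{x-\sigma_j}\ .
\end{equation}
For $N=1,2,3$ they are expressed by the beta function, Gauss' function ${}_2F_1$ and Appell's function $F_1$. Brown and Dupont \cite{BD} lift the Taylor series of $L_\Sigma$ at $s_0=\cdots=s_N=0$ to matrices $\FL^\mm_\Sigma$ and $\FL^\varpi_\Sigma$, whose coefficients are motivic and de Rham periods of the category $\MT(k)$ of mixed Tate motives over $k$. They prove that, up to powers of the Lefschetz period, the motivic coaction is
\begin{equation}\label{eq:coaction}
\Delta\FL^\mm_\Sigma=\FL^\mm_\Sigma\otimes\FL^\varpi_\Sigma\ .
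\end{equation}
They read this as evidence for a theory of motives depending on the exponents $s_l$, compatible with the usual theory. One would like to know how much of the usual theory it contains. There are two reasons to expect that it contains little.
\begin{enumerate}
\item[(M)] The matrix $L_\Sigma$ only sees the \emph{metabelian} quotient of the fundamental groupoid of $\mathbb A^1\setminus\Sigma$. Its coefficients are single integrals of products of logarithms, whereas a general period of the groupoid is an iterated integral of arbitrary length. For $\Sigma=\{0,1\}$ one obtains only polynomials in the numbers $\zeta(n)$ \cite{Dri}.
\item[(P)] By \eqref{eq:coaction}, the motivic Lie algebra acts through $N\times N$ matrices over a commutative ring. These satisfy \emph{polynomial identities}, starting in degree $2N$, whereas the motivic Lie algebra is free.
\end{enumerate}
We show that when $\Sigma$ is allowed to vary in $k$, the Lauricella functions give all mixed Tate periods in every weight in which (P) does not forbid it.

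\subsection{Contents}
Let $\Pe^{\mm,+}$ be the ring of effective motivic periods of $\MT(k)$, graded so that logarithms and $2\pi i$ have weight one. Let $\cH=\Pe^{\mm,+}$ if $k\not\subset\R$, and let $\cH$ be the subring fixed by the real Frobenius if $k\subset\R$. Fix any $0<\varepsilon<1/2$, and call $\Sigma$ \emph{standard} if
$$|\sigma_1-1|<\varepsilon\qquad\hbox{and}\qquad|\sigma_j|>\varepsilon^{-1}\quad\hbox{for }2\leq j\leq N\ .$$
For such $\Sigma$ we define the first row of $\FL^\mm_\Sigma$ using the straight path from $0$ to $\sigma_1$ and principal branches. Its coefficients of total degree $n$ in the $s_l$ lie in $\cH_n$.

\begin{thm}\label{thm:main}
Let $n,N\geq1$.
\begin{enumerate}[(i)]
\item If $n<2N$, then $\cH_n$ is spanned over $\Q$ by the coefficients of degree $n$ of the first row of $\FL^\mm_\Sigma$, where $\Sigma$ ranges over the standard subsets of $k$ with $N+1$ elements.
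\item If $n\geq2N$, then $\cH_n$ is not contained in the span of the coefficients of the matrices $\FL^\mm_\Sigma$, even if all entries, all paths and all $\Sigma\subset k$ with $N+1$ elements are allowed.
\end{enumerate}
\end{thm}

Part $(i)$ is a linear statement: it uses no products and no extension of $k$. It implies that \eqref{eq:coaction} determines the coaction on every element of $\cH$. To rephrase it in terms of motives, note that the coefficients of degree $\leq n$ of the first row of $\FL^\varpi_\Sigma$ span a graded comodule over the motivic Hopf algebra. Let $M_{\Sigma,n}$ be the corresponding object of $\MT(k)$.

\begin{cor}\label{cor:motives}
Let $n<2N$. Every object of $\MT(k)$ whose weight-graded pieces are sums of $\Q(0),\ldots,\Q(-n)$ is a subquotient of a direct sum of Tate twists of motives $M_{\Sigma,n}$ with $|\Sigma|=N+1$. The motivic Galois group of $\MT(k)$ acts faithfully on the collection of the metabelian quotients of the de Rham fundamental groupoids of the curves $\mathbb A^1_k\setminus\Sigma$, for $\Sigma\subset k$ finite.
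\end{cor}

Taking periods gives a statement in which motives do not appear.

\begin{cor}\label{cor:numbers}
Every multiple zeta value of weight $n$ is a $\Q$-linear combination of integrals
\begin{equation}\label{eq:single}
\int_0^1\log^{n-1}\!\big(f(t)\big)\,\frac{dt}{t-c}\ ,
\end{equation}
where $c\in\Q\setminus[0,1]$, and $f\in\Q[t]$ is positive on $(0,1)$ and has at most $\lfloor n/2\rfloor+2$ distinct roots, all rational. More generally, the period of any element of $\cH_n$ is such a combination, with $f$ and $c$ defined over $k$, the roots of $f$ in $k\setminus(0,1)$, and a continuous branch of $\log f$ in place of positivity. With $k$ large enough, this applies to every multiple polylogarithm at algebraic arguments.
\end{cor}

The proof is by duality and has three parts. In \S\ref{sec:coord} we put coordinates on $\cH_n$, using the coaction and the single-valued period maps at all archimedean places. A linear form $\Psi$ which kills the Lauricella coefficients becomes an identity, valid at the rational points of a configuration space. It involves analytic functions of the $\sigma_i$ and multilinear functions of the elements $\sigma_j-\sigma_i$ of $k^\times$. Nothing is known in advance about the size of the latter.

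The second part, in \S\S\ref{sec:primes}--\ref{sec:localglobal}, shows that the leading term of such an identity also holds when the configurations at different places are chosen independently. A rational configuration with given behaviour at some primes has differences which are divisible by other primes, and the difficulty is to cancel their contributions. We count the configurations in which each difference is a prescribed element times a long product of primes of size $y$. The joint distribution of any $n$ of these auxiliary primes turns out not to depend on which primes divide the prescribed elements. The auxiliary primes therefore cancel on average, with an error which is small compared with the largest value of $\Psi$ on primes of size $y$. Since the prescribed primes may themselves have size $y$, we can apply this to that largest value.

The third part, in \S\ref{sec:local}, shows that the Lauricella matrices satisfy no such local identity in weight $n<2N$. The results above are deduced in \S\ref{sec:end}.

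\subsection{Example}
Let $N=2$ and $z=\sigma_1/\sigma_2$. Then
$$(L_\Sigma)_{12}=s_2\,z\,\sigma_1^{s_0}\,\beta(1+s_0,1+s_1)\;{}_2F_1(1-s_2,1+s_0,2+s_0+s_1;z)\ .$$
The proof shows that the motivic Taylor coefficients of this function, together with the powers of $\log\sigma_1$, span $\cH_n$ for $n\leq3$, for every number field and with $|z|$ as small as one likes. In weight four they do not: evaluating the symbol on four distinct valuations of $k$ and antisymmetrising kills them all. Appell's function suffices exactly up to weight five, and each further variable gains two weights.

\subsection{Comments}

\subsubsection{Earlier work}
Goncharov conjectured that multiple polylogarithms span all framed mixed Tate motives \cite[Conjecture 17(a)]{Gon}. Brown \cite{BrMTZ} proved a finer statement over $\Z$, and Deligne \cite{Del} over certain cyclotomic rings. For number fields the conjecture was proved by Kupers, Rudenko and Sierra \cite[Corollary B]{KRS}, using the $E_\infty$-homology of general linear groups and automorphic results of Borel and Yang. They also describe all relations among polylogarithms modulo products, which we do not. The coefficients of $\FL^\mm_\Sigma$ are particular motivic multiple polylogarithms, so Theorem \ref{thm:main} contains their spanning statement. We do not use their results.

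Rudenko \cite{Rud} showed that, modulo products, multiple polylogarithms of weight $n$ reduce to functions of $\lfloor n/2\rfloor$ variables. Charlton, Radchenko and Rudenko \cite{CRR} reduced further to one function in each weight and depth, after extracting roots. The number of cross-ratios needed in Theorem \ref{thm:main} is also $\lfloor n/2\rfloor$. Those reductions, however, use the full fundamental groupoid and not its metabelian quotient.

\subsubsection{Sources of the method}
The coordinates of \S\ref{sec:coord} are a variant of the decomposition of motivic periods into words \cite{BrMTZ,BrNotes}. In weight one, the duality argument is that of `sets of uniqueness' for additive functions, due to K\'atai and Elliott \cite{Ell}. Zagier \cite{Zag} used the abundance of solutions of $S$-unit equations to produce elements of higher Bloch groups. The tools of \S\ref{sec:primes} are classical: Linnik's device for bounding the number of exceptional characters, Brun's sieve, and Vinogradov's bilinear estimate \cite{IK}. We replace a weight by a simpler one with nearly the same Fourier coefficients, as in work on linear patterns of primes \cite{GT,Kai2}, but we need coefficients larger than the primes themselves. Finally, \S\ref{sec:local} adapts the `staircase' $\E_{11}\E_{12}\E_{22}\cdots\E_{NN}$ of matrix units, which shows that $N\times N$ matrices have no identity of degree less than $2N$ \cite{AL}.

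\subsubsection{Limitations}
The proof is not effective, and gives no bound for the heights of the points needed to express a given period. It does not preserve ramification: a multiple zeta value is written in terms of motives ramified at many primes. It is a statement about values at algebraic points, and we do not claim an analogue for polylogarithms as functions.

\subsubsection*{Convention}
Weights are half of the Hodge-theoretic weights. Except in $2\pi i$, the letter $\pi$ denotes a prime element of the ring of integers $\Or$ of $k$, that is, a generator of a non-zero prime ideal. We write $d=[k:\Q]$ and $k_\infty=k\otimes_\Q\R$. We choose one embedding $v:k\to\C$ for each archimedean place, including the given embedding $v_0$, and set $|x|_v=|v(x)|$.

\section{Notations relating to motivic periods and Lauricella functions}

We collect the facts that we need from \cite{DG,BrNotes,BD}.

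\subsection{Tannakian}\label{sub:tann}
\begin{enumerate}
\item The category $\MT(k)$ is equivalent to that of finite-dimensional graded comodules over a connected graded Hopf algebra $\cA$. One has $\cA_1=k^\times\otimes\Q$, and the space of primitive elements of $\cA_m$ is $\mathrm{Ext}^1(\Q(0),\Q(m))=K_{2m-1}(k)\otimes\Q$. We identify $\cA$ with the algebra of canonical de Rham periods $[M,f,\omega]^\varpi$ whose covector $f$ has weight zero. In coaction formulae we set $\Lef^\varpi=1$.
\item The rings $\Pe^{\mm,+}$ and $\cH$ are graded right $\cA$-comodules. The coinvariants of $\Pe^{\mm,+}$ are $\Q[\Lef^\mm]$, where $\per(\Lef^\mm)=2\pi i$. If $k\subset\R$, those of $\cH$ are $\Q[(\Lef^\mm)^2]$.
\item Each embedding $v$ gives a single-valued period map $\s_v:\cA\to\C$. On a primitive element of weight $m$ with period $p\in\C/(2\pi i)^m\Q$ at $v$, it takes the value $p-(-1)^m\overline p$, which is twice the Beilinson regulator. Call a pair $(m,v)$ with $m\geq1$ \emph{allowed} if $v$ is complex or $m$ is odd. By Borel's theorem \cite{Bor} and the comparison of regulators \cite{Bur}, for each $m\geq2$ the forms $\s_v$ with $(m,v)$ allowed have no common kernel on $K_{2m-1}(k)\otimes\C$.
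\end{enumerate}

\subsection{Hypergeometric}\label{sub:hyp}
Let $\cE$ be the set of \emph{edges} $e=\{i,j\}$, for $0\leq i<j\leq N$. Write $\delta_e(\sigma)=\sigma_j-\sigma_i$ and $\delta=(\delta_e)_{e\in\cE}$. Let $\E_{ij}$ be the $N\times N$ matrix units. Define matrices $R_e$ by
$$R_{ij}=s_j(\E_{ii}-\E_{ij})+s_i(\E_{jj}-\E_{ji})\quad(i\geq1)\ ,\qquad R_{0j}=s_0\E_{jj}+s_j\sum_{i\neq j}(\E_{ij}-\E_{ii})\ .$$
We use the following results of \cite{BD}.
\begin{enumerate}
\item The coefficients of degree $m$ of $\FL^\mm_\Sigma$ and $\FL^\varpi_\Sigma$ lie in $\Pe^{\mm,+}_m$ and $\cA_m$. The constant terms are the identity matrix. Formula \eqref{eq:coaction} holds, as does the same formula with $\mm$ replaced by $\varpi$ \cite[Theorem 1.2 and \S8.2]{BD}.
\item One has $\per(\FL^\mm_\Sigma)=L_\Sigma$ and $\s_v(\FL^\varpi_\Sigma)=\overline{L_{v\Sigma}}(-s)^{-1}L_{v\Sigma}(s)$, where the bar conjugates the Taylor coefficients \cite[Theorem 1.1 and (1.5)]{BD}.
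\item The linear term of $\FL^\varpi_\Sigma$ has diagonal entries $s_0\otimes\sigma_i+\sum_{l\neq0,i}s_l\otimes(1-\sigma_i/\sigma_l)$ and off-diagonal entries $-s_j\otimes(1-\sigma_i/\sigma_j)$ \cite[\S\S6.3, 7.1]{BD}. In other words, it equals $\sum_eR_e\otimes\delta_e(\sigma)$.
\end{enumerate}
We also need the classical differential equation of $L_\Sigma$.

\begin{lem}\label{lem:ode}
One has $dL_\Sigma=L_\Sigma\,\omega$, where $\omega=\sum_eR_e\,d\log\delta_e$.
\end{lem}

\begin{proof}
Let $(I_1,\ldots,I_N)$ be a row of $L_\Sigma$. By analytic continuation we may suppose that the $s_l$ have large real parts. For $l\neq j$, differentiation under the integral and partial fractions give
$$\frac{\partial I_j}{\partial\sigma_l}=\frac{s_lI_j-s_jI_l}{\sigma_l-\sigma_j}-\frac{s_l}{\sigma_l}\,I_j\ ,$$
as required. The derivative in $\sigma_j$ follows, since $I_j$ is homogeneous of degree $s_0$ and $\sum_eR_e$ is the scalar $s_0$.
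\end{proof}

Choose a small open ball $\cU\subset k_\infty^{N+1}$ on which all $\delta_e(x)$ are invertible and $\{v_0(x_i-x_0)\}$ satisfies the inequalities defining a standard set. For $x\in\cU$, let $P(x)$ be the first row of \eqref{eq:L} at the points $v_0(x_i-x_0)$. Let $S_v(x)$ be the matrix $\overline L(-s)^{-1}L(s)$ at the points $v(x_i-x_0)$. Denote their parts of degree $m$ in $s$ by $P_m$ and $S_{m,v}$. For any embedding $\iota:k\to\C$ put $\omega_\iota=\sum_eR_e\,d\log\iota(\delta_e)$. Then
\begin{equation}\label{eq:odes}
dP=P\,\omega_{v_0}\ ,\qquad dS_v=\omega_{\overline v}\,S_v+S_v\,\omega_v\ ,\qquad S_{1,v}=\sum_eR_e\log|\delta_e|_v^2\ ,
\end{equation}
with $P_0=(1,0,\ldots,0)$ and $S_{0,v}=1$.

\section{Coordinates on motivic periods}\label{sec:coord}

In this section we restate Theorem \ref{thm:main} $(i)$ as the non-existence of certain identities.

\begin{defn}
A \emph{word} $w=[m]\,\ell_1\cdots\ell_q$ consists of a \emph{head} $[m]$ of weight $m\geq0$, with $m$ even if $k\subset\R$, and $q\geq0$ \emph{letters}. A letter is either a \emph{star} $*$, of weight one, or an allowed pair $(m',v)$, of weight $m'$. A word is \emph{reduced} if it has no letter $(1,v)$. Set
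$$T_n=\bigoplus_w\,(k^\times\otimes\C)^{\otimes j(w)}\ ,$$
where $w$ ranges over the reduced words of total weight $n$, and $j(w)$ is the number of stars in $w$.
\end{defn}

Define $\Xi:\cH_n\otimes\C\to T_n$ as follows. Its $w$-component is the iterated coaction with values in $\cH_m\otimes\cA_{m_1}\otimes\cdots\otimes\cA_{m_q}$, where $m_i$ is the weight of $\ell_i$, followed by $\per$ on the first factor, by $\s_v$ at each letter $(m_i,v)$, and by the identity at each star.

\begin{lem}\label{lem:inj}
The map $\Xi$ is injective.
\end{lem}

\begin{proof}
We use induction on $n$. Let $\xi\neq0$. If $\xi$ is coinvariant, it is a multiple of $(\Lef^\mm)^n$, and its component at the word $[n]$ is non-zero. Otherwise let $m\geq1$ be least such that the component of $\Delta\xi$ in $\cH_{n-m}\otimes\cA_m\otimes\C$ is non-zero. By coassociativity and minimality, its right-hand factors are primitive. If $m\geq2$, it stays non-zero after applying $\s_v$ for some allowed $(m,v)$, by \S\ref{sub:tann} (3). If $m=1$ we use a star. Now apply the induction hypothesis to the left-hand factor.
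\end{proof}

Given a word $w$ with head $[m]$ and $j$ stars, and matrices $X_1,\ldots,X_j$, let $\ev_w(x;X_1,\ldots,X_j)$ be the following row vector. Multiply $P_m(x)$ on the right by one matrix for each letter, in order: $X_i$ for the $i$th star, and $S_{m',v}(x)$ for a letter $(m',v)$.

A linear form $\Psi$ on $T_n$ is a family of multilinear maps $\Psi_w:(k^\times)^{j(w)}\to\C$. For $g\in(k^\times)^{\cE}$ and $x\in\cU$ put
\begin{equation}\label{eq:Phi}
\Phi(g,x)=\sum_w\ \sum_{e_1,\ldots,e_j\in\cE}\Psi_w(g_{e_1},\ldots,g_{e_j})\ \ev_w(x;R_{e_1},\ldots,R_{e_j})\ ,\qquad j=j(w)\ .
\end{equation}
Let $\sigma\in k^{N+1}\cap\cU$ and $\Sigma=\{\sigma_i-\sigma_0\}$. By \S\ref{sub:hyp} (1)--(3), applying $\Psi\circ\Xi$ to the part of degree $n$ of the first row of $\FL^\mm_\Sigma$ gives exactly $\Phi(\delta(\sigma),\sigma)$.

By the \emph{principal coefficients} of a row of $N$ homogeneous polynomials of degree $n$ in $s$, we mean the coefficient of $s_0^n$ in the first entry and all coefficients of the other entries. The next three sections prove the following result.

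\begin{thm}\label{thm:dual}
Let $1\leq n<2N$. If the principal coefficients of $\Phi(\delta(\sigma),\sigma)$ vanish for all $\sigma\in k^{N+1}\cap\cU$, then $\Psi=0$.
\end{thm}

\section{Configurations whose differences are products of primes}\label{sec:primes}

This section does not involve motives. Its goal is Corollary \ref{cor:indep}.

Fix a $\Z$-basis $o_1=1,\ldots,o_d$ of $\Or$. It identifies $\Or\subset k_\infty$ with $\Z^d\subset\R^d$, and so defines volumes, boxes (products of intervals) and cubes. Throughout, $y$ is a large integer, $\cL=\log y$, $\ee(t)=\exp(2\pi it)$ and $\varphi(q)=|(\Or/q)^\times|$. Implied constants may depend on any quantity which is fixed as $y\to\infty$, such as the exponents $A$, $B$, $D$, $j$, $u$ below.

\subsection{Good primes}
Let $\Omega=\{x\in k_\infty:\frac12<|x|_v<2\hbox{ for all }v\}$. Fix a smooth function $\rho$ on $k_\infty$ with integral $1$, positive on $\Omega$ and zero elsewhere. Let $\rho_j$ be the density of a product of $j$ independent variables with density $\rho$, so that
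\begin{equation}\label{eq:rho}
\rho_j(t)=\int\rho(g)\,\rho_{j-1}(t/g)\,\frac{dg}{|\Nm g|}\ .
\end{equation}
It is smooth, and positive exactly where $2^{-j}<|t|_v<2^j$ for all $v$.

Mitsui's prime number theorem \cite{Mit}, in the form \cite[Theorem 1.2.1]{Kai}, gives a constant $c_k>0$ such that for every $A$,
$$\sum_{\pi\in yC,\ \pi\equiv r\,(q)}\log|\Nm\pi|=\frac{c_k\,y^d\vol(C)}{\varphi(q)}+O(y^d\cL^{-A})\ ,$$
uniformly for boxes $C$ in a fixed bounded set, positive integers $q\leq\cL^A$, and $r\in(\Or/q)^\times$. Put $W^0(\pi)=c_k^{-1}y^{-d}\rho(\pi/y)\log|\Nm\pi|$ for prime elements $\pi$, and $W^0=0$ elsewhere. An ideal has $O(1)$ generators in $y\Omega$. Hence a multiplicative convolution $f$ of $j$ functions lying between $0$ and $W^0$ is supported in a cube of side $O(y^j)$ and satisfies
\begin{equation}\label{eq:sup}
\|f\|_1\ll1\ ,\qquad\|f\|_\infty\ll\cL^jy^{-jd}\ .
\end{equation}

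We shall need equidistribution for moduli much larger than $y$. We obtain it by discarding a few primes. Let $K\geq1$ be an integer. Call a primitive character $\chi$ of a group $(\Or/\mathfrak f)^\times$, extended by zero to $\Or$, \emph{$K$-exceptional} if $\Nm\mathfrak f\leq y^K$ and $|\sum_{\pi\in yC}W^0(\pi)\chi(\pi)|\geq\cL^{-K}$ for some box $C$.

\begin{lem}
For fixed $K$ there are at most $\cL^{O(1)}$ characters which are $K$-exceptional.
\end{lem}

\begin{proof}
Moving the faces of $C$ to a grid of mesh $\cL^{-K-2}$ changes the sum by $O(\cL^{-K-1})$. So we may fix one of $\cL^{O(1)}$ boxes $C$ and count the $\chi$ for which the sum is at least $\frac12\cL^{-K}$ in absolute value. Let $h=4K$, and let $f$ be the $h$-fold convolution of $W^0\mathbf 1_{yC}$. It is supported in a cube of side $\asymp y^h$. There are $O(y^{2K})$ primitive characters with $\Nm\mathfrak f\leq y^K$. For two distinct ones, $\chi\overline{\chi'}$ has mean zero and is periodic modulo an integer $\leq y^{2K}$, so its sum over the cube is $O(y^{2K+h(d-1)})$. The Gram matrix of these characters on the cube therefore has absolute row sums $O(y^{hd})$. Hence
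$$\sum_\chi\Big|\sum_{\pi\in yC}W^0(\pi)\chi(\pi)\Big|^{2h}=\sum_\chi\Big|\sum_mf(m)\chi(m)\Big|^2\ll y^{hd}\|f\|_2^2\ll\cL^h$$
by \eqref{eq:sup}, and the claim follows.
\end{proof}

Thus at most $\cL^{O(1)}$ rational primes $p>y/2$ divide the norm of the conductor of a $K$-exceptional character. Choose $K(y)\to\infty$ so slowly that, for $K=K(y)$, there are at most $y^{1/2}$ of them. Call the other rational primes $p>y/2$ \emph{good}, and call a positive integer good if all its prime factors are good. Note that every prime element of $y\Omega$ lies over a rational prime $p>y/2$.

\begin{defn}
Let $\Pi_y$ be the set of prime elements of $y\Omega$ which lie over good primes. Let $W$ be the restriction of $W^0$ to $\Pi_y$, and $W_j$ its $j$-fold multiplicative convolution.
\end{defn}

Fix $A$ and $D$. Let $Q\leq y^D$ be good, let $q\leq\cL^A$, and let $\chi$ be a character of $(\Or/qQ^2)^\times$. Then for every box $C$,
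\begin{equation}\label{eq:char}
\sum_{\pi\in yC}W(\pi)\chi(\pi)=\mathbf 1_{\chi=1}\int_C\rho+O(\cL^{-A})\ .
\end{equation}
Indeed, replacing $W$ by $W^0$ and $\chi$ by the associated primitive character changes the sum by $O(y^{-1/3})$. If the conductor divides $q$, use Mitsui's theorem on small boxes. If not, its norm is divisible by a good prime, so the character is not $K(y)$-exceptional.

\subsection{A model for products of primes}
Call a prime ideal \emph{small} if it lies over a rational prime $\leq\exp(\cL^{1/4})$, and call $m\in\Or$ \emph{rough} if no small prime divides it. Put $V=\prod_{\pp\ \mathrm{small}}(1-1/\Nm\pp)$, so that $V^{-1}\ll\cL^{d/4}$ by Mertens' estimate. Our model for $W_j$ is
$$W'_j(m)=y^{-jd}\,\rho_j(m/y^j)\,V^{-1}\,\mathbf 1_{m\ \mathrm{rough}}\ .$$

\begin{lem}[Brun's sieve]\label{lem:brun}
Let $\Lambda\subset\Or^l$ be a submodule containing $M\Or^l$, where $M$ is a positive integer. For each small $\pp$ let $Z_\pp\subset\Lambda$ be a union of cosets of $\pp\Lambda$, of density $\zeta_\pp\ll1/\Nm\pp$ in $\Lambda$. In a cube $C$ of side at least $My^{1/2}$, the number of points of $\Lambda$ lying in no $Z_\pp$ is
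$$\frac{\vol(C)}{[\Or^l:\Lambda]}\Big(\prod_\pp(1-\zeta_\pp)+O\big(\exp(-\sqrt{\cL})\big)\Big)\ .$$
\end{lem}

\begin{proof}
Let $h=\lceil\sqrt\cL\rceil$. Stop the inclusion-exclusion formula before the $h$-fold intersections. The error is at most the sum of the indicator functions of those intersections. There are $y^{o(1)}$ intersections of at most $h$ sets. Each is periodic modulo an integer $My^{o(1)}$, and its density is the product of the densities, by the Chinese remainder theorem. So each is counted with relative error $y^{-1/2+o(1)}$. Finally $\sum\zeta_\pp\ll\log\cL$, so the $h$-fold intersections have total density at most $(\sum\zeta_\pp)^h/h!\ll\exp(-h)$.
\end{proof}

\begin{prop}\label{prop:fourier}
Fix $A$, $D$ and $j\geq4D+5$. For all good $Q\leq y^D$, all $r\in(\Or/Q)^\times$ and all $\theta\in\mathrm{Hom}(\Or,\R/\Z)$,
$$\sum_{m\equiv r\,(Q)}\big(W_j(m)-W'_j(m)\big)\,\ee(\theta(m))\ll Q^{-d}\cL^{-A}\ .$$
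\end{prop}

\begin{proof}
Call $\theta$ \emph{$B$-major} if $\theta=\xi+y^{-j}\eta$, where $qQ^2\xi=0$ for some positive integer $q\leq\cL^B$, and $\eta$ is a real linear form with coefficients bounded by $\cL^B$. In (a) and (b) we show that if the sum for $W_j$ or for $W'_j$ exceeds $Q^{-d}\cL^{-A}$ in absolute value, then $\theta$ is $B$-major for some fixed $B$. In (c) we treat the major case.

(a) Write $W_j=W_{j_1}*W_{j_2}$ with $j_1,j_2\geq D+1$, and put $M_1=y^{j_1}/Q$, $M_2=y^{j_2}/Q$. Fix $1\leq i\leq d$. Split the sum over $m=m_1m_2$ according to the at most $Q^d$ possible pairs of classes modulo $Q$. Split each part into $O((M_1M_2)^{d-1})$ sums in which $m_1$ runs through a progression of step $Qo_i$ and $m_2$ through one of step $Q$. By \eqref{eq:sup}, one of these gives
$$\Big|\sum_{|t_1|\ll M_1}\sum_{|t_2|\ll M_2}a_{t_1}b_{t_2}\,\ee(\alpha t_1t_2)\Big|\gg M_1M_2\,\cL^{-A-j}\ ,\qquad\alpha=Q^2\theta(o_i)\ ,$$
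with $|a_{t_1}|,|b_{t_2}|\leq1$. Let $B_1=2(A+j)+4$. By Dirichlet's theorem there is a reduced fraction $a/q_i$ with $q_i\leq M_1M_2\cL^{-B_1}$ and $|\alpha-a/q_i|\leq\cL^{B_1}/(q_iM_1M_2)$. Vinogradov's bilinear estimate \cite[Chapter 13]{IK} bounds the double sum by
$$O\Big(M_1M_2\Big(\frac1{q_i}+\frac1{M_1}+\frac1{M_2}+\frac{q_i}{M_1M_2}\Big)^{1/2}\cL\Big)\ .$$
Hence $q_i\leq\cL^{B_1}$. Since $Q^2M_1M_2=y^j$, we see with $q=q_1\cdots q_d$ that $\theta$ is $dB_1$-major.

(b) As in the proof of Lemma \ref{lem:brun}, we may replace $\mathbf 1_{m\ \mathrm{rough}}$ by $\sum_{\mathfrak d}\mu(\mathfrak d)\mathbf 1_{\mathfrak d\mid m}$, where $\mathfrak d$ ranges over the products of fewer than $\lceil\sqrt\cL\rceil$ distinct small primes. This costs $O(Q^{-d}V^{-1}\exp(-\sqrt\cL))$. Expand $V^{-1}$ times this sum as $\sum_\xi c_\xi\,\ee(\xi(m))$. There are $y^{o(1)}$ terms, and each $\xi$ has finite order $q_\xi\leq y^{o(1)}$ prime to $Q$. The ideals $\mathfrak d$ killed by $\xi$ are all multiples of the largest ideal killed by $\xi$, whose norm is at least $q_\xi$. So $|c_\xi|\leq V^{-2}/q_\xi\ll\cL^d/q_\xi$. By partial summation, the contribution of $\xi$ is
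$$\ll|c_\xi|\,Q^{-d}\big(1+y^jQ^{-1}\|Q(\theta+\xi)\|\big)^{-1}\ ,$$
where $\|\cdot\|$ is the distance to $0$ in $(\R/\Z)^d$. The points $Q\xi$ are distinct, with mutual distances at least $y^{-o(1)}$. So all terms but one contribute $O(Q^{-d}y^{-1/2})$ in total. For the remaining term we must have $q_\xi\ll\cL^{A+d}$ and $\|Q(\theta+\xi)\|\ll\cL^{A+d}Qy^{-j}$. Thus $\theta$ is $(A+d+1)$-major.

(c) Let $\theta$ be $B$-major. The function $\ee(\xi(m))$ is constant on classes modulo $qQ^2$. Both weights vanish on the classes which are not prime to $q$, and there are $\varphi(qQ^2)/\varphi(Q)\ll\varphi(qQ^2)Q^{-d}$ other classes above $r$. So it suffices to prove, for $r'\in(\Or/qQ^2)^\times$ and for both $F=W_j$ and $F=W'_j$, that
\begin{equation}\label{eq:major}
\sum_{m\equiv r'\,(qQ^2)}F(m)\,\ee(\eta(m/y^j))=\frac1{\varphi(qQ^2)}\Big(\int\rho_j(t)\,\ee(\eta(t))\,dt+O(\cL^{-A})\Big)\ .
\end{equation}
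For $W'_j$, apply Lemma \ref{lem:brun} on cubes of side $y^j\cL^{-A-B}$. The proportion of rough elements in the class $r'$ is $Vq^d/\varphi(q)$ up to the stated error, and $\varphi(Q^2)=Q^{2d}(1+O(1/y))$. This gives \eqref{eq:major}.

For $W_j$, cover $\Omega$ by disjoint cubes of side $\cL^{-A-B}$, and fix $j$ of them, $C_1,\ldots,C_j$. The total weight of the tuples $\pi_i\in yC_i$ with product congruent to $r'$ is
$$\frac1{\varphi(qQ^2)}\sum_\chi\overline\chi(r')\prod_{i=1}^j\ \sum_{\pi\in yC_i}W(\pi)\chi(\pi)\ .$$
For $\chi\neq1$ we bound the first factor by \eqref{eq:char}, with an exponent as large as we please. Divide the other factors into two groups of at least $2D+2$. By \eqref{eq:sup}, the convolution of either group gives mass $O(\cL^j(qQ^2)^{-d})$ to each residue class. By Parseval's identity and the Cauchy--Schwarz inequality, the absolute values of the products of these $j-1$ factors therefore have sum $O(\cL^j)$ over all $\chi$. So the total weight is $\varphi(qQ^2)^{-1}(\prod_i\int_{C_i}\rho+O(\cL^{-A'}))$ for any fixed $A'$. The phase $\eta(m/y^j)$ varies by $O(\cL^{-A})$ on each of the $\cL^{O(1)}$ tuples of cubes. Summing over them gives \eqref{eq:major}.
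\end{proof}

\subsection{Counting configurations}
Fix a finite set $\cS$ of prime ideals containing those of norm $\leq N$.

\begin{defn}
A \emph{system} is a family $a=(a_e)_{e\in\cE}$, in which $a_e$ is the product of an $\cS$-unit $\alpha_e\in\Or$ and of $D_e$ elements of $\Pi_y$, not necessarily distinct. Its \emph{type} $(\alpha_e,D_e)_e$ is kept fixed as $y\to\infty$. It is \emph{admissible} if for every prime ideal $\pp$ there is a $\sigma\in\Or^{N+1}$ with $\ord_\pp\delta_e(\sigma)=\ord_\pp a_e$ for all $e$.
\end{defn}

Let $u$ be a large integer, and put $u_e=u-D_e$ and $\tilde a_e=a_e/y^{D_e}$. The $\tilde a_e$ stay in a compact subset of $k_\infty^\times$. A \emph{solution} of $a$ consists of $\sigma\in\Or^{N+1}$ and elements $\pi_{e,i}\in\Pi_y$ such that
$$\delta_e(\sigma)=a_e\,\pi_{e,1}\cdots\pi_{e,u_e}\qquad\hbox{for all }e\in\cE\ .$$
Its \emph{position} is $x=\sigma/y^u$. Let $\Lambda_a=\{\sigma\in\Or^{N+1}:a_e\mid\delta_e(\sigma)\hbox{ for all }e\}$. For a box $\cB\subset k_\infty^{N+1}$ set
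$$Z(a)=y^{ud(N+1-|\cE|)}\,\frac{\prod_e|\Nm a_e|}{[\Or^{N+1}:\Lambda_a]}\ ,\qquad J(a,\cB)=\int_{\cB}\prod_e\frac{\rho_{u_e}(\delta_e(x)/\tilde a_e)}{|\Nm\tilde a_e|}\,dx\ .$$

\begin{prop}\label{prop:count}
Fix a type, a box $\cB$, and $u$ large enough in terms of $d$ and $\sum_eD_e$. There is a constant $\mathfrak S>0$, depending only on the $\alpha_e$, such that
$$\frac1{Z(a)}\sum_{\mathrm{solutions},\ x\in\cB}\ \prod_{e,i}W(\pi_{e,i})=\mathfrak S\,J(a,\cB)+o(1)\ ,$$
uniformly over the admissible systems $a$ of that type.
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_a$, $a'_e=a_e/\alpha_e$ and $m_e=\delta_e/a_e:\Lambda\to\Or$. By admissibility, each $m_e$ is surjective modulo every prime. The integer $Q=\prod_e|\Nm a'_e|^2$ is good and is at most $y^D$, where $D=2d\sum_eD_e+1$. We require $u_e\geq4D+5$ for all $e$. Let $Q_0$ be a fixed positive integer divisible by all $\alpha_e$, so that $\Lambda\supset Q_0Q\Or^{N+1}$. Note that $Q/a'_e$ is divisible by every prime ideal dividing $Q$.

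Put $F_e=y^{u_ed}W_{u_e}$ and $F'_e=y^{u_ed}W'_{u_e}$. Both are $O(\cL^{u+d})$. With $H=y^{ud(N+1)}/[\Or^{N+1}:\Lambda]$, the quantity to be estimated is
\begin{equation}\label{eq:sum}
\frac1{H\prod_e|\Nm\tilde a_e|}\sum_{\sigma\in\Lambda\cap y^u\cB}\ \prod_eF_e(m_e(\sigma))\ .
\end{equation}

We first replace $F_e$ by $F'_e$, one edge at a time. Split $\Lambda$ into cosets $r+Q_0Q\Or^{N+1}$ and write $\sigma_i=r_i+Q_0Qt_i$. Each $t_i$ ranges over a box of side $O(M)$, where $M=y^u/Q$, and there are $O(HM^{-d(N+1)})$ cosets. Since $Q$ has $O(1)$ prime ideal factors, each of norm $>y/2$, the cosets on which some $m_e$ is not prime to $Q$ form a proportion $O(1/y)$. They contribute $o(1)$ to \eqref{eq:sum} with either weight.

Consider another coset, and an edge $e=\{i,j\}$ with $i<j$. Then $(F_e-F'_e)(m_e(\sigma))=f(t_j-t_i)$, where
$$f(t)=(F_e-F'_e)\big(m_e(r)+(Q_0Q/a_e)\,t\big)\ .$$
A class modulo $Q_0Q/a_e$ is the intersection of a class modulo $Q_0/\alpha_e$, whose indicator function is a combination of $O(1)$ additive characters, with a union of $|\Nm a'_e|$ classes modulo $Q$. In our case these classes are prime to $Q$. Additive characters of an ideal extend to $\Or$, so Proposition \ref{prop:fourier} gives
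$$\|\widehat f\,\|_\infty\ll y^{u_ed}\,|\Nm a'_e|\,Q^{-d}\cL^{-A}\ll M^d\cL^{-A}\ .$$
When the $t_l$ with $l\neq i,j$ are fixed, the remaining factors and the condition $\sigma\in y^u\cB$ form a product $g(t_i)g'(t_j)$. By Parseval's identity,
$$\Big|\sum_{t_i,t_j}g(t_i)g'(t_j)f(t_j-t_i)\Big|\leq\|\widehat f\,\|_\infty\|g\|_2\|g'\|_2\ll M^{2d}\cL^{(u+d)|\cE|-A}\ .$$
For large $A$, the replacement thus changes \eqref{eq:sum} by $o(1)$.

Now apply Lemma \ref{lem:brun} on cubes of side $y^u/\cL$, taking for $Z_\pp$ the set where $\pp$ divides some $m_e$. The functions $\rho_{u_e}(m_e/y^{u_e})=\rho_{u_e}(\delta_e(x)/\tilde a_e)$ vary by $o(1)$ on each cube. It remains to see that $V^{-|\cE|}\prod_{\pp\ \mathrm{small}}(1-\zeta_\pp)$ tends to a positive limit $\mathfrak S$. For $\pp\in\cS$, the number $1-\zeta_\pp$ depends only on the $\alpha_e$, and is positive by admissibility. For the other small primes,
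$$1-\zeta_\pp=\prod_{i=1}^N\Big(1-\frac i{\Nm\pp}\Big)=\Big(1-\frac1{\Nm\pp}\Big)^{|\cE|}\Big(1+O\big((\Nm\pp)^{-2}\big)\Big)\ ,$$
since $|\cE|=1+\cdots+N$. These factors are positive as well, and the result follows.
\end{proof}

Let $\PP_a$ be the measure on solutions of $a$ which gives each one the mass $\prod W(\pi_{e,i})/(\mathfrak SZ(a))$.

\begin{cor}\label{cor:indep}
Let $a$, $a'$ be admissible systems of fixed types with the same $D_e$, and let $u$ be large enough in terms of $d$, $n$ and $\sum_eD_e$. Let $h$ be a continuous function on a closed box $\cB$. Let $f$ be any function of at most $n$ of the $\pi_{e,i}$, with $|f|\leq1$. Then
$$\int_{x\in\cB}f\,h(x)\,d\PP_a-\int_{x\in\cB}f\,h(x)\,d\PP_{a'}\longrightarrow0\ ,$$
uniformly in $f$, as $y\to\infty$ and all $a'_e/a_e\to1$ in $k_\infty$.
\end{cor}

\begin{proof}
By subdividing $\cB$ we may assume that $h=1$. Let $c$ denote a tuple of values of the variables on which $f$ depends, and $W(c)$ the product of their weights. Multiplying each entry of $c$ into the corresponding $a_e$ gives a system $ac$. Call $c$ generic if its entries generate distinct prime ideals which divide no $a_e$. In that case $ac$ is admissible, since a configuration can have just one difference divisible by a given prime of large norm, and exactly once. Moreover $Z(ac)=Z(a)$, because each entry $\pi$ multiplies the index of $\Lambda_a$ by $|\Nm\pi|$. By Proposition \ref{prop:count}, the solutions of $a$ with $x\in\cB$ and with a given generic $c$ have mass $W(c)(J(ac,\cB)+o(1))$.

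The sum of $W(c)$ over non-generic $c$ is $o(1)$. By \eqref{eq:char} and \eqref{eq:rho}, we have $\sum_cW(c)J(ac,\cB)=J(a,\cB)+o(1)$. This is the total mass of the solutions with $x\in\cB$, up to $o(1)$, so those with non-generic $c$ have mass $o(1)$. Therefore
$$\int_{x\in\cB}f\,d\PP_a=\sum_cf(c)\,W(c)\,J(ac,\cB)+o(1)\ .$$
The function $J(ac,\cB)$ depends on $a$ only through the $D_e$ and, uniformly continuously, the $\tilde a_e$.
\end{proof}

\section{From global identities to local identities}\label{sec:localglobal}

Suppose that $\Psi\neq0$ and that the principal coefficients of $\Phi(\delta(\sigma),\sigma)$ vanish on $k^{N+1}\cap\cU$. We extract from $\Psi$ a non-zero leading term, and show that it satisfies a much stronger identity.

\subsection{Passage to the limit}
Choose $\cS$ so large that some $\Psi_w$ is non-zero on the group $\Gamma$ of $\cS$-units. By a \emph{generator} we mean an element of a fixed finite generating set of $\Gamma$, or a ratio $\pi/\pi'$ with $\pi,\pi'\in\Pi_y$. Let $\|\Psi\|_y>0$ be the maximum of $|\Psi_w|$ over all $w$ and all tuples of generators.

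Fix a non-principal ultrafilter on the integers $y$. From now on, limits and the phrase `almost all $y$' refer to it, and we identify sequences which agree for almost all $y$. Let $\cG$ be the group of sequences $g=(g_y)$ in which $g_y$ is a product of a bounded number of generators and their inverses. Then
$$\Psi^\infty_w(g_1,\ldots,g_j)=\lim_y\ \Psi_w(g_{1,y},\ldots,g_{j,y})\,/\,\|\Psi\|_y$$
defines multilinear forms on $\cG$. They are not all zero, because the maximum is attained at the same $w$ for almost all $y$. Let $\Phi^\infty$ be given by \eqref{eq:Phi} with $\Psi^\infty$ in place of $\Psi$.

The \emph{primes of $\cG$} are the elements of $\cS$ and the \emph{large primes}, namely the sequences of ideals $(\pi_y)$ with $\pi_y\in\Pi_y$. Each prime $p$ defines $\ord_p:\cG\to\Z$. The \emph{support} of $g$ is the finite set of $p$ with $\ord_pg\neq0$. For each large $p$ choose a sequence $\pi_p$ of elements of $\Pi_y$ which generate it. Associate elements of $\Pi_y$ differ by a unit from a finite set independent of $y$. So every $g\in\cG$ can be written as
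\begin{equation}\label{eq:factor}
g=\gamma\prod_{p\ \mathrm{large}}\pi_p^{\ord_pg}\ ,\qquad\hbox{with}\quad\gamma\in\Gamma\quad\hbox{and}\quad\sum_{p\ \mathrm{large}}\ord_pg=0\ .
\end{equation}
Let $\cK$ be the kernel of $\lim:\cG\to k_\infty^\times$. By \eqref{eq:char}, every open subset of $\Omega$ contains an unbounded number of points $\pi/y$. Thus every element of $\Omega$ is the limit of a sequence of ratios $\pi/\pi'$ whose support avoids any given finite set. As $\Omega$ generates $k_\infty^\times$, the map $\lim$ is onto. Correcting limits by such ratios, we also obtain:
\begin{equation}\label{eq:approx}
\parbox{0.82\textwidth}{For every prime $p$ and every finite set $F$ of primes of $\cG$, there is a $\beta\in\cK\otimes\Q$ with $\ord_p\beta=1$ whose support does not meet $F\setminus\{p\}$.}
\end{equation}

\begin{lem}\label{lem:leading}
There are an integer $j\geq0$ and multilinear maps $\psi_w:\cK^j\to\C$, not all zero, with the following property. They are indexed by the words of weight $n$ with $j$ stars, not necessarily reduced. Let $g\in\cG^{\cE}$, $b\in\cK^{\cE}$ and $x\in\cU$, with $\lim g=\delta(x)$. Then $\Phi^\infty(gb^\lambda,x)$ is a polynomial of degree $\leq j$ in $\lambda\in\Z$, in which the coefficient of $\lambda^j$ is
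\begin{equation}\label{eq:Theta}
\Theta(b,x)=\sum_w\ \sum_{e_1,\ldots,e_j}\psi_w(b_{e_1},\ldots,b_{e_j})\ \ev_w(x;R_{e_1},\ldots,R_{e_j})\ .
\end{equation}
\end{lem}

\begin{proof}
Let $j$ be the largest integer such that some $\Psi^\infty_w$ is non-zero on a tuple with $j$ entries in $\cK$. Fix a reduced word $w$ and $j$ of its stars, and place elements $\beta_1,\ldots,\beta_j$ of $\cK$ there. The resulting form in the other arguments vanishes as soon as one of them lies in $\cK$. It therefore comes from a multilinear form on $k_\infty^\times$. This form is bounded on $\Omega$, since the elements of $\Omega$ are limits of generators. An additive function on $k_\infty^\times$ which is bounded near $1$ is a unique linear combination of the functions $\log|\cdot|_v^2$. So our form is a unique linear combination of products of these functions, and the coefficients are multilinear in the $\beta_i$.

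Each such product assigns a place $v$ to each of the other stars. Replacing those stars by the letters $(1,v)$ gives a word $w'$ with $j$ stars, and every word of weight $n$ with $j$ stars arises exactly once in this way. Let $\psi_{w'}$ be the corresponding coefficient. The claim follows from multilinearity and the formula for $S_{1,v}$ in \eqref{eq:odes}.
\end{proof}

\subsection{The local-global principle}
Extend the $\psi_w$ and $\Theta$ to $\cK_\Q=\cK\otimes\Q$. For $C\subset\{0,\ldots,N\}$, let $\mathbf 1_C\in\Z^{\cE}$ be the indicator function of the edges contained in $C$. A family of subsets is \emph{nested} if any two of them are disjoint or comparable.

\begin{defn}
An element $b\in\cK_\Q^{\cE}$ is \emph{arboreal} if, for every prime $p$ of $\cG$, the vector $(\ord_pb_e)_e$ is a linear combination of the $\mathbf 1_C$ with $C$ in some nested family, which may depend on $p$.
\end{defn}

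\begin{prop}\label{prop:localglobal}
For every arboreal $b$ and every $x\in\cU$, the principal coefficients of $\Theta(b,x)$ vanish.
\end{prop}

\begin{proof}
Since $\Theta$ is homogeneous in $b$, we may assume that $b\in\cK^{\cE}$ and that the linear combinations in the definition have integer coefficients. Suppose that the claim fails. Then there are a multiple $c$ of a principal coefficient and a closed box $\cB\subset\cU$ of positive volume such that $\mathrm{Re}\,c(\Theta(b,x))\geq1$ on $\cB$.

We first construct admissible systems. A maximal nested family $\mathcal T$ of subsets with at least two elements is the set of internal vertices of a binary tree with leaves $0,\ldots,N$. For any positive integers $h_C$ and any prime ideal $\pp$, the vector $\sum_{C\in\mathcal T}h_C\mathbf 1_C$ is of the form $\ord_\pp\delta(\sigma)$. Indeed, take $t\in\Or$ with $\ord_\pp t=1$, label the two children of each $C$ by $0$ and $1$, and put $H_C=\sum_{C'\supset C}h_{C'}$. Then let $\sigma_i$ be the sum of the $t^{H_C}$ over those $C$ whose child labelled $1$ contains $i$.

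Let $p$ range over $\cS$ and the supports of the $b_e$. For each $p$, extend the nested family given by the definition to a maximal one $\mathcal T_p$. Let $\varpi_p$ be $\pi_p$ if $p$ is large, and a generator of a positive power of $p$ if $p\in\cS$. Set
$$a^\lambda_e=b_e^\lambda\prod_p\varpi_p^{\,h\,|\{C\in\mathcal T_p\,:\,e\subset C\}|}\qquad\hbox{for }0\leq\lambda\leq j\ .$$
If $h$ is large, then by \eqref{eq:factor} and the previous paragraph each $a^\lambda$ is an admissible system of fixed type, for almost all $y$. (At the remaining primes, the residue field has at least $N+1$ elements.) These systems have the same $D_e$, and $\lim a^\lambda_e/a^0_e=1$. Choose $u$ so large that Corollary \ref{cor:indep} applies and that $J(a^0,\cB)$ is bounded below by a positive constant.

Choose $\pi_0\in\Pi_y$ with $\pi_0/y\to1$. For arbitrary $\pi_{e,i}\in\Pi_y$ and $x\in\cB$ put
$$G_\lambda=\frac{c(\Phi(g^{(\lambda)},x))}{\|\Psi\|_y}\ ,\qquad\hbox{where}\quad g^{(\lambda)}_e=\pi_0^{-u}\,a^\lambda_e\prod_{i=1}^{u_e}\pi_{e,i}\ .$$
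Each $g_e^{(\lambda)}$ is a fixed element of $\Gamma$ times $u$ ratios $\pi/\pi_0$. By multilinearity, $G_\lambda$ is a sum of a bounded number of terms $f\,h(x)$. Here $f$ is a bounded function of at most $n$ of the $\pi_{e,i}$, and $h$ is one of finitely many continuous functions on $\cU$. On a solution of $a^\lambda$ with position $x\in\cB$, we have $g^{(\lambda)}=\delta(x')$, where $x'=\sigma/\pi_0^u$ lies in $k^{N+1}\cap\cU$ and $x'-x\to0$. By hypothesis $c(\Phi(g^{(\lambda)},x'))=0$. So $G_\lambda\to0$ uniformly on these solutions. Corollary \ref{cor:indep} now gives
$$\lim\int_{x\in\cB}G_\lambda\,d\PP_{a^0}=\lim\int_{x\in\cB}G_\lambda\,d\PP_{a^\lambda}=0\ .$$

The integral of $G=\sum_\lambda(-1)^{j-\lambda}\binom j\lambda G_\lambda$ against $\PP_{a^0}$ therefore tends to $0$, while the total mass does not. Hence, for almost all $y$, there is a solution of $a^0$ with position in $\cB$ at which $\mathrm{Re}\,G\leq1/2$. These solutions define an element $g=g^{(0)}$ of $\cG^{\cE}$ and a limiting position $x\in\cB$, with $\lim g=\delta(x)$ and $g^{(\lambda)}=gb^\lambda$. By Lemma \ref{lem:leading}, $\lim G=j!\,c(\Theta(b,x))$, whose real part is at least $1$. This is a contradiction.
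\end{proof}

\section{Absence of local identities}\label{sec:local}

This section is algebraic. We write $\cK_\Q$ additively, and use only its property \eqref{eq:approx}.

\begin{prop}\label{prop:local}
Let $1\leq n<2N$, and let $\Theta$ be given by \eqref{eq:Theta}, where the $\psi_w$ are not all zero. Then some principal coefficient of $\Theta(b,x)$ is non-zero for some arboreal $b$ and some $x\in\cU$.
\end{prop}

We choose one non-zero value of one $\psi_w$ with care, and then isolate it from all the others.

\subsection{Choice of a word}
The \emph{archimedean letters} of a word are its letters $(m,v)$, together with its head if this has positive weight. Among the words with $\psi_w\neq0$, keep those with the least number $l$ of archimedean letters. If some of these have head $[0]$, keep only those. Call the remaining words \emph{minimal}.

A \emph{filling} is a word $w$ with elements $\beta_1,\ldots,\beta_j$ of $\cK_\Q$ placed at its stars. Its \emph{value} is $\psi_w(\beta_1,\ldots,\beta_j)$. An \emph{overlap} is a pair of stars which are adjacent in $w$ and whose entries have intersecting supports. Let $\nu$ be the least number of overlaps in a filling of a minimal word with non-zero value.

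\begin{lem}\label{lem:filling}
There are a filling of a minimal word with non-zero value, a partition of its stars into \emph{runs} of adjacent stars, and an equivalence relation $\sim$ on the runs, such that:
\begin{enumerate}[(i)]
\item all stars in a run have the same entry;
\item inequivalent runs have entries with disjoint supports, and adjacent runs are inequivalent;
\item the number of pairs of adjacent stars lying in a common run is $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a filling of a minimal word with non-zero value and $\nu$ overlaps. For $i=1,\ldots,j$ in turn, let $F$ be the union of the supports of the current entries. By \eqref{eq:approx}, we can write
$$\beta_i=\beta'+\sum_p\ord_p(\beta_i)\,\beta^{(p)}\ ,$$
where $p$ ranges over the support of $\beta_i$, $\ord_p\beta^{(p)}=1$, the support of $\beta^{(p)}$ meets $F$ only in $p$, and that of $\beta'$ avoids $F$. Replace $\beta_i$ by one of $\beta'$, $\beta^{(p)}$ for which the value is non-zero. This creates no overlap. At the end, the support of each entry contains at most one prime which occurs in another entry. We call it the \emph{shared prime} of the entry. The entry has order $1$ there.

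Define the runs to be the maximal chains of overlaps, including single stars. All entries in a run of length at least two have the same shared prime. Declare two distinct runs equivalent if they have the same shared prime. Then $(ii)$ and $(iii)$ hold.

Consider a run of length at least two, with shared prime $p$. Replace one of its entries $\beta$ by any $\beta''$ such that $\ord_p\beta''=1$ and no other prime in the support of $\beta''$ occurs in the other entries. The value does not change: the support of $\beta-\beta''$ meets that of no other entry, so the filling with entry $\beta-\beta''$ has fewer than $\nu$ overlaps. By such steps and \eqref{eq:approx}, we can replace all entries of the run by new ones, and then replace these by the original ones in any order. The value is therefore invariant under permutations within each run. By polarisation, it remains non-zero when the entries of each run are all replaced by one suitable linear combination of them. This gives $(i)$ and preserves $(ii)$ and $(iii)$.
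\end{proof}

Fix such a filling, with underlying word $w$. Reading $w$ from left to right, give one index to each run, and $m$ consecutive indices to each archimedean letter of weight $m$. The indices are $1,\ldots,r$, where $1\leq r\leq n\leq2N-1$. Put $N'=\lfloor r/2\rfloor+1\leq N$. Denote the entry and the length of the run with index $t$ by $\beta_t$ and $m_t$. Extend $\sim$ to all indices, making each index of an archimedean letter equivalent only to itself. Then $t\not\sim t+1$ for all $t$.

\subsection{A staircase}
Set $s_1=\cdots=s_N=1$, keeping $s_0$ as a variable. For $\epsilon\in\Q^{\cE}$ write $R(\epsilon)=\sum_e\epsilon(e)R_e$. If $C\subset\{1,\ldots,N\}$, then $R(\mathbf 1_C)/|C|$ is the orthogonal projection onto the vectors supported on $C$ with sum zero. We attach a vector $\epsilon_t$ and a matrix $X_t$ to each index $t$.
\begin{enumerate}[--]
\item For $t=2i-1$, let $C=\{0\}\cup\{i'\leq i:2i'-1\sim t\}$ and $\epsilon_t=\mathbf 1_C-\mathbf 1_{C\setminus\{i\}}$. Put $X_t=\E_{ii}$. Then $R(\epsilon_t)$ is $s_0X_t$ plus a constant matrix.
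\item For $t=2i$, let $h\leq i$ be least such that $2h,2h+2,\ldots,2i$ are all equivalent. Let $I=\{h,\ldots,i\}$, $C=I\cup\{i+1\}$ and $\epsilon_t=\mathbf 1_C/|C|-\mathbf 1_I/|I|$. Put $X_t=R(\epsilon_t)$. It is the orthogonal projection onto the vector with entries $1$ on $I$, $-|I|$ at $i+1$, and $0$ elsewhere.
\end{enumerate}

\begin{lem}\label{lem:stair}
\begin{enumerate}[(i)]
\item The subsets used to define the $\epsilon_t$, for $t$ in one equivalence class, form a nested family.
\item One has $X_t^2=X_t$, and $X_tX_{t'}=0$ if $t\sim t'$ and $t\neq t'$.
\item For a permutation $\tau$ of $\{1,\ldots,r\}$, the $(1,N')$ entry of $X_{\tau(1)}\cdots X_{\tau(r)}$ is non-zero if and only if $\tau$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a class. Its odd indices give a chain of subsets. A maximal progression $2h,2h+2,\ldots,2i$ in the class gives a chain of initial segments of $\{h,\ldots,i+1\}$, and different progressions give disjoint intervals. If $h\leq i'\leq i+1$, then $2i'-1$ is adjacent to an index of the progression, so it is not in the class. The intervals are therefore disjoint from the subsets given by odd indices. This proves $(i)$. It also shows that the $X_t$ in the class are orthogonal projections onto pairwise orthogonal vectors, which is $(ii)$.

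For $(iii)$, if $r$ is even we multiply on the right by $\E_{N'N'}$, which does not change the entry. The product then contains the $N'$ matrices $\E_{ii}$ and the $N'-1$ matrices $X_{2i}$. The former are pairwise orthogonal, so the two kinds must alternate if the entry is to be non-zero. The $\E_{ii}$ then describe a path from $1$ to $N'$ through all of $1,\ldots,N'$. Each step of the path uses a different $X_{2i}$, whose vector must be non-zero at both ends of the step. The vector of $X_{2i}$ is supported in $\{1,\ldots,i+1\}$. So the last step uses $X_{2N'-2}$. Delete it. If $N'>2$, only one of the remaining vectors is non-zero at $N'-1$, so $N'-1$ is the end of the remaining path. By induction, $\tau$ is the identity. For the identity, the entry is $\prod_i(X_{2i})_{i,i+1}\neq0$.
\end{proof}

\subsection{Symbols}
View $k_\infty^{N+1}$ as a real form of $\prod_\iota\C^{N+1}$, where $\iota$ ranges over all embeddings of $k$. On the complement of the hyperplanes $\iota(\delta_e)=0$, the forms $d\log\iota(\delta_e)$ are linearly independent in cohomology. By \eqref{eq:odes}, the coefficients of $P_m$ and $S_{m,v}$ are restrictions to $\cU$ of homotopy-invariant iterated integrals of length $\leq m$ in these forms. Such a function $f$ is determined by its restriction to $\cU$. By Chen's theory \cite{Chen}, its part of length $m$, called its \emph{symbol}, is therefore well defined. We view the symbol as a linear form $\langle\,\cdot\,,f\rangle$ on the non-commutative polynomials of degree $m$ in dual variables $z_{e,\iota}$.

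Let $\xi$ be a Lie polynomial of degree $m$ in the variables belonging to a single $\iota$, and let $\xi(R)$ be its image under $z_{e,\iota}\mapsto R_e$. Left and right multiplications commute, and reversing words multiplies $\xi$ by $(-1)^{m-1}$. So \eqref{eq:odes} gives
\begin{equation}\label{eq:pairing}
\langle\xi,P_m\rangle=\mathbf 1_{\iota=v_0}\,P_0\,\xi(R)\ ,\qquad\langle\xi,S_{m,v}\rangle=\big(\mathbf 1_{\iota=v}+(-1)^{m-1}\mathbf 1_{\iota=\overline v}\big)\,\xi(R)\ .
\end{equation}
Symbols multiply by the shuffle product, and Lie polynomials are primitive for the dual coproduct. Hence, for homogeneous Lie polynomials $\xi_i$,
\begin{equation}\label{eq:leibniz}
\langle\xi_1\cdots\xi_l,\,f_1\cdots f_{l'}\rangle=\sum_\kappa\ \prod_{q=1}^{l'}\Big\langle\prod_{\kappa(i)=q}\xi_i\,,\,f_q\Big\rangle\ .
\end{equation}
Here $\kappa$ ranges over the maps $\{1,\ldots,l\}\to\{1,\ldots,l'\}$ for which degree and length agree in each factor. If all lengths are positive, such a map is onto.

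\begin{proof}[Proof of Proposition \ref{prop:local}]
Suppose that the principal coefficients of $\Theta(b,x)$ vanish for all arboreal $b$ and all $x$. For rational numbers $\lambda_t$, indexed by the runs, put
$$b_e=\sum_t\lambda_t\,\epsilon_t(e)\,\beta_t\ .$$
The runs whose entries contain a given prime in their support are all equivalent. So $b$ is arboreal, by Lemma \ref{lem:stair} $(i)$. To each archimedean letter of $w$, with indices $t,\ldots,t+m-1$, attach the Lie polynomial
$$[\cdots[[z_t,z_{t+1}],z_{t+2}],\ldots,z_{t+m-1}]\ ,\qquad\hbox{where}\quad z_{t'}=\sum_e\epsilon_{t'}(e)\,z_{e,\iota}\ .$$
Here $\iota=v_0$ for the head, and $\iota=\overline v$ for a letter $(m,v)$. Call these polynomials $\xi_1,\ldots,\xi_l$. Take the coefficient of $\prod_t\lambda_t^{m_t}$ in $\Theta(b,x)$, and pair its symbol of length $n-j$ with $\xi_1\cdots\xi_l$.

Consider a word $w'$ which contributes. By \eqref{eq:leibniz} it has at most $l$ archimedean letters. By minimality it has exactly $l$, and $\kappa$ is a bijection which preserves weights. The polynomial of a letter $(m,v)$ cannot be matched with the head of $w'$. Indeed, by \eqref{eq:pairing} this would require $\overline v=v_0$, so that $v=v_0$ is real and $m$ is odd, whereas heads then have even weight. If $w$ has head $[0]$, it follows that $w'$ has head $[0]$. If the head of $w$ has positive weight, then so has that of $w'$, by the definition of minimal words, and the two heads are matched. In both cases $w'$ is minimal. By \eqref{eq:pairing}, each letter $(m,v)$ of $w$ is matched with a letter $(m,v)$ of $w'$, with a factor $2$ if $v$ is real and $(-1)^{m-1}$ if $v$ is complex.

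The result is thus a non-zero constant times a sum over \emph{arrangements}. An arrangement is an ordering of the archimedean letters of $w$ together with $m_t$ identical copies of each run $t$, the head coming first. It defines a filling. Its term is the value of this filling times $P_0$ times the ordered product of the matrices $R(\epsilon_t)$ and $\xi_i(R)$.

Let $n_0$ be the number of odd indices, the index of a run $t$ being counted $m_t$ times. Take the coefficient of $s_0^{n_0}$ in the $N'$th entry. This replaces each $R(\epsilon_t)$ by $X_t$, including inside the commutators. The number obtained is zero. If $N'\geq2$, this is because the whole entry vanishes. If $N'=1$, then $r=1$ and $n_0=n$, so we have again used a principal coefficient.

We now show that only one term survives. If an arrangement has adjacent copies of two distinct equivalent runs, its term is zero by Lemma \ref{lem:stair} $(ii)$. Otherwise its overlaps are between adjacent copies of the same run. If the copies of some run are not consecutive, there are fewer than $\nu$ overlaps, by Lemma \ref{lem:filling} $(iii)$, and the value is zero. In the remaining arrangements, use $X_t^{m_t}=X_t$ and expand the commutators. This gives products $X_{\tau(1)}\cdots X_{\tau(r)}$, of which only $X_1\cdots X_r$ contributes, by Lemma \ref{lem:stair} $(iii)$. That product occurs only in the original arrangement, with coefficient $1$. Hence the value of the chosen filling is zero, a contradiction.
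\end{proof}

Theorem \ref{thm:dual} follows: if $\Psi\neq0$, then Lemma \ref{lem:leading} and Proposition \ref{prop:localglobal} contradict Proposition \ref{prop:local}.

\section{Periods and motives}\label{sec:end}

We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n<2N$. By Theorem \ref{thm:dual}, the images under $\Xi$ of the principal coefficients of degree $n$ of the first rows of the $\FL^\mm_\Sigma$, for standard $\Sigma$, span $T_n$. Since $\Xi$ is injective, these coefficients span $\cH_n\otimes\C$, and hence $\cH_n$. This proves $(i)$. As $N$ can be taken arbitrarily large, it also shows that $\Xi$ is an isomorphism in every weight.

Now let $n\geq2N$, and choose distinct prime ideals $\pp_1,\ldots,\pp_{2N}$. Compose the iterated coaction $\Pe^{\mm,+}_n\to(k^\times\otimes\Q)^{\otimes n}$ with the non-zero linear form
$$\ord_{\pp_1}^{\otimes(n-2N)}\otimes\sum_{\tau}\sgn(\tau)\,\ord_{\pp_{\tau(1)}}\otimes\cdots\otimes\ord_{\pp_{\tau(2N)}}\ ,$$
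where $\tau$ ranges over all permutations. The composite is non-zero on $\cH_n$, because $\Xi$ is onto. Put $Y_i=\sum_e\ord_{\pp_i}(\delta_e(\sigma))R_e$. By \eqref{eq:coaction}, the composite sends the part of degree $n$ of $\FL^\mm_\Sigma$ to
$$Y_1^{n-2N}\sum_\tau\sgn(\tau)\,Y_{\tau(1)}\cdots Y_{\tau(2N)}\ .$$
By the Amitsur--Levitzki theorem \cite{AL}, the alternating sum vanishes for any $N\times N$ matrices over a commutative ring. The coefficients of other degrees have other weights, so $(ii)$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:motives}]
The components of $\Xi$ at words with head $[0]$ make sense on $\cA_m$. They are jointly injective there, by the proof of Lemma \ref{lem:inj}, and they take the same values on $\FL^\varpi_\Sigma$ as on $\FL^\mm_\Sigma$. So for $m<2N$, the space $\cA_m$ is spanned by the coefficients of degree $m$ of the first rows of the $\FL^\varpi_\Sigma$. In other words, $\cA_{\leq n}$ is the sum of the comodules of the $M_{\Sigma,n}$. The coaction embeds a graded comodule concentrated in degrees $0,\ldots,n$ into a finite direct sum of shifts of $\cA_{\leq n}$. Its image is finite-dimensional, so it lies in a quotient of a finite direct sum of Tate twists of the $M_{\Sigma,n}$.

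The series $\FL^\varpi_\Sigma$ is built from the abelianisation $\overline F$ and the beta quotients $\overline{F_j}$ of the translate $F$ of the canonical de Rham path by an element of the Galois group \cite[\S\S6.2, 7.1]{BD}. These factor through the metabelian quotient, since $F\mapsto\left(\begin{smallmatrix}\overline F&\overline{F_j}\\0&1\end{smallmatrix}\right)$ is a homomorphism to a metabelian group. An element which acts trivially on all the metabelian quotients acts trivially on $\Q(1)$, so it is a point of $\mathrm{Spec}\,\cA$. It kills all coefficients of positive degree of all $\FL^\varpi_\Sigma$. It therefore kills $\cA_{>0}$, and is the identity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:numbers}]
Take $N=\lfloor n/2\rfloor+1$. We have shown that the principal coefficients span $\cH_n$. By \cite[\S\S4.1, 6.4]{BD}, their periods are rational multiples of $\log^n\sigma_1$ and of the convergent integrals
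$$\int_0^{\sigma_1}\log^{m_0}(x)\prod_{l=1}^N\log^{m_l}(1-x/\sigma_l)\,\frac{dx}{x-\sigma_j}\ ,\qquad2\leq j\leq N\ ,\quad\sum_{l=0}^Nm_l=n-1\ .$$
A monomial of degree $n-1$ is a rational linear combination of $(n-1)$th powers of linear forms with non-negative integer coefficients $c_0,\ldots,c_N$. Substituting $x=\sigma_1t$, we obtain integrals \eqref{eq:single} with
$$f(t)=(\sigma_1t)^{c_0}\prod_{l=1}^N(1-t\sigma_1/\sigma_l)^{c_l}\qquad\hbox{and}\qquad c=\sigma_j/\sigma_1\ .$$
If $\sigma_1\neq1$, then $\frac1n\log^n\sigma_1$ is the integral \eqref{eq:single} with $f(t)=1+(\sigma_1-1)t$ and $c=1/(1-\sigma_1)$. In both cases $|c|>1$, and $f$ has at most $N+1$ distinct roots, all in $k\setminus(0,1)$. If $k\subset\R$, then $f$ is positive on $(0,1)$. Finally, a multiple zeta value of weight $n$ is the period of an element of $\cH_n$ for $k=\Q$. The same holds for a multiple polylogarithm of weight $n$, for any non-real number field $k$ containing its arguments \cite{DG}.
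\end{proof}

\begin{thebibliography}{CRR25}

\bibitem[AL50]{AL}
S.~A. Amitsur and J.~Levitzki.
Minimal identities for algebras.
{\em Proc. Amer. Math. Soc.}, 1:449--463, 1950.

\bibitem[BD23]{BD}
F.~Brown and C.~Dupont.
Lauricella hypergeometric functions, unipotent fundamental groups of the punctured Riemann sphere, and their motivic coactions.
{\em Nagoya Math. J.}, 249:148--220, 2023.

\bibitem[BG02]{Bur}
J.~I. Burgos~Gil.
{\em The regulators of Beilinson and Borel}.
CRM Monograph Series 15. Amer. Math. Soc., 2002.

\bibitem[Bor77]{Bor}
A.~Borel.
Cohomologie de $SL_n$ et valeurs de fonctions z\^eta aux points entiers.
{\em Ann. Scuola Norm. Sup. Pisa (4)}, 4:613--636, 1977.

\bibitem[Bro12]{BrMTZ}
F.~Brown.
Mixed Tate motives over $\Z$.
{\em Ann. of Math. (2)}, 175:949--976, 2012.

\bibitem[Bro17]{BrNotes}
F.~Brown.
Notes on motivic periods.
{\em Commun. Number Theory Phys.}, 11:557--655, 2017.

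\bibitem[Che77]{Chen}
K.-T. Chen.
Iterated path integrals.
{\em Bull. Amer. Math. Soc.}, 83:831--879, 1977.

\bibitem[CRR25]{CRR}
S.~Charlton, D.~Radchenko, and D.~Rudenko.
Multiple polylogarithms and the Steinberg module.
{\em Preprint: arXiv:2505.02202}, 2025.

\bibitem[Del10]{Del}
P.~Deligne.
Le groupe fondamental unipotent motivique de $\mathbf G_m-\mu_N$, pour $N=2,3,4,6$ ou $8$.
{\em Publ. Math. IH\'ES}, 112:101--141, 2010.

\bibitem[DG05]{DG}
P.~Deligne and A.~B. Goncharov.
Groupes fondamentaux motiviques de Tate mixte.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 38:1--56, 2005.

\bibitem[Dri90]{Dri}
V.~G. Drinfeld.
On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline\Q/\Q)$.
{\em Algebra i Analiz}, 2(4):149--181, 1990.

\bibitem[Ell74]{Ell}
P.~D.~T.~A. Elliott.
A conjecture of K\'atai.
{\em Acta Arith.}, 26:11--20, 1974.

\bibitem[Gon95]{Gon}
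A.~B. Goncharov.
Polylogarithms in arithmetic and geometry.
In {\em Proceedings of the International Congress of Mathematicians (Z\"urich, 1994)}, pages 374--387. Birkh\"auser, 1995.

\bibitem[GT10]{GT}
B.~Green and T.~Tao.
Linear equations in primes.
{\em Ann. of Math. (2)}, 171:1753--1850, 2010.

\bibitem[IK04]{IK}
H.~Iwaniec and E.~Kowalski.
{\em Analytic number theory}.
Colloquium Publications 53. Amer. Math. Soc., 2004.

\bibitem[Kai22]{Kai}
W.~Kai.
Notes on Mitsui's prime number theorem with Siegel zeros.
{\em Preprint: arXiv:2209.11816}, 2022.

\bibitem[Kai23]{Kai2}
W.~Kai.
Linear patterns of prime elements in number fields.
{\em Preprint}, 2023.

\bibitem[KRS26]{KRS}
A.~Kupers, D.~Rudenko, and I.~Sierra.
Mixed Tate motives over number fields.
{\em Preprint: arXiv:2608.26392}, 2026.

\bibitem[Mit56]{Mit}
T.~Mitsui.
Generalized prime number theorem.
{\em Japan. J. Math.}, 26:1--42, 1956.

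\bibitem[Rud23]{Rud}
D.~Rudenko.
On the Goncharov depth conjecture and a formula for volumes of orthoschemes.
{\em J. Amer. Math. Soc.}, 36:1003--1060, 2023.

\bibitem[Zag91]{Zag}
D.~Zagier.
Polylogarithms, Dedekind zeta functions, and the algebraic $K$-theory of fields.
In {\em Arithmetic algebraic geometry (Texel, 1989)}, Progr. Math. 89, pages 391--430. Birkh\"auser, 1991.

\end{thebibliography}

\end{document}
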